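# Exact travelling solitons of the discrete nonlinear Schrödinger equation and the sharp powers for dispersion on the lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional discrete nonlinear Schrödinger equation with on-site nonlinearity $|u|^{p-1}u$ has exact, exponentially localized travelling solitons. They exist for every $p>1$, including the cubic case, and every speed in $(0.4344\ldots,2)$. They can be arbitrarily small in $\ell^r$ when $p<1+3r$. It follows that small $\ell^2$ data scatter if and only if $p\ge7$, that Weinstein's decay conjecture is false for $5\le p<7$, and that the power $7$ in the known $\ell^2$ asymptotic stability theorems cannot be lowered.

## 1. Introduction

Kopylova and Teschl [KT] proved $\ell^1\to\ell^\infty$ decay at the rate $t^{-1/3}$ for the discrete Dirac operator
$$\mathcal D_0=\begin{pmatrix}m&d\\ d^*&-m\end{pmatrix},\qquad (du)_n=u_n-u_{n+1},$$
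and its perturbations. Their motivation was the asymptotic stability of lattice solitons. The rate is slower than the continuum rate $t^{-1/2}$ because the dispersion relation has an inflection point. Nonlinear theorems based on such estimates therefore require high powers. We show that this restriction is real: the inflection point produces small travelling solitons.

Let $F(z)=|z|^{p-1}z$ with $p>1$. We study the discrete nonlinear Schrödinger equation
$$i\dot u_n+u_{n+1}+u_{n-1}+F(u_n)=0,\qquad n\in\mathbb Z. \tag{1}$$
The usual term $-2u_n$ has been removed by a gauge transformation. The substitution $u_n\mapsto(-1)^n\bar u_n$ reverses the sign of $F$, so both signs are covered. Equation (1) is also the massless case of the nonlinear Dirac lattice
$$i\dot{\mathbf w}=\mathcal D_0\mathbf w-\mathbf F(\mathbf w),\qquad \mathbf F(w^1,w^2)=(F(w^1),F(w^2)), \tag{2}$$
through $u_{2n}=(-1)^nw^2_n$ and $u_{2n+1}=(-1)^{n+1}w^1_n$.

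### Previous results

**Small data.** The Strichartz estimates of Stefanov and Kevrekidis [SK] give scattering of small $\ell^2$ data for $p\ge7$. The estimates of Mielke and Patz [MPa] give $\|u(t)\|_{\ell^\infty}\lesssim t^{-1/3}\|u(0)\|_{\ell^1}$ for small $\ell^1$ data when $p>4$. Small standing waves obstruct decay of small $\ell^r$ data only for $p<1+2r$. This leaves the ranges $5\le p<7$ in $\ell^2$ and $3\le p\le4$ in $\ell^1$. Weinstein [W] proved that for $p\ge5$ ground states exist only above a positive $\ell^2$ threshold. He conjectured that solutions below the threshold decay.

**Asymptotic stability.** For $p\ge7$, small $\ell^2$ perturbations of suitable standing waves resolve into a standing wave and a dispersive wave [CT, KPS, MY]. Mizumachi and Pelinovsky [MPe] lowered the power for localized perturbations.

**Travelling solitons.** A moving lattice soliton always resonates with linear waves. Formal asymptotics indicate that a single hump radiates in the cubic equation [OB]. Bernier and Faou [BF] constructed approximate travelling waves on long finite time intervals. Double-humped solitons of the third-order NLS equation were found by formal and numerical methods [CA, YA]. Pelinovsky and Rothos [PR] derived that equation as a normal form for the cubic lattice near speed $2$, and inferred double-humped lattice solitons there. To my knowledge, no proof that (1) has an exact localized travelling wave was available for any $p$.

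### New results

A *travelling soliton* is a solution $u_n(t)=e^{i(\theta n+\omega t)}\phi(n-ct)$ of (1) with $c\neq0$, where $\phi\in C^1(\mathbb R)$ is nonzero and decays exponentially at both ends. Let $h_*=4.4934\ldots$ solve $h-\arctan h=\pi$, and put
$$c_*=2/\sqrt{1+h_*^2}=0.4344\ldots$$

**Theorem A.** *Let $p>1$.*

1. *For every $c\in(c_*,2)$ there is a sequence of travelling solitons of speed $c$ with amplitudes tending to zero.*
2. *If $r\ge1$ and $p<1+3r$, there is a sequence of travelling solitons with $c\to2$ and $\sup_t\|u(t)\|_{\ell^r}\to0$.*

**Corollary B.** *All sufficiently small $\ell^2$ solutions of (1) scatter if and only if $p\ge7$. For $p<7$ there are arbitrarily small $\ell^2$ data with $\inf_t\|u(t)\|_{\ell^\infty}>0$, so Weinstein's conjecture is false on $\mathbb Z$ for $5\le p<7$. For $p<4$ such data can be arbitrarily small in $\ell^1$, so the threshold $4$ of Mielke and Patz cannot be lowered.*

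Next add a term $-V_nu_n$ to the left side of (1), where $V$ is real and exponentially decaying ($V=0$ is allowed). Let $e^{i\Omega t}\varphi\ne0$ be an exponentially decaying standing wave. Its Hessian is the real-linear operator
$$(\mathcal Hv)_n=(\Omega+V_n)v_n-v_{n+1}-v_{n-1}-F'(\varphi_n)v_n .$$
Assume the usual energetic stability condition, in the real inner product of $\ell^2$:
$$|\langle\mathcal Hv,v\rangle|\gtrsim\|v\|_{\ell^2}^2\qquad\text{for }v\perp\varphi,\ i\varphi. \tag{3}$$
It holds for small waves bifurcating from a unique eigenvalue and for large one-site waves. These are the two types treated in [CT, KPS, MY].

**Theorem C.** *Assume (3), $1\le r\le2$ and $1<p<1+3r$. For every $\delta>0$ there are a solution $u$ of the equation with potential and a travelling soliton $u^*$ of (1) such that*
$$\|u(0)-\varphi\|_{\ell^r}<\delta,\qquad \|u(t)-e^{i\Omega t}\varphi-u^*(t)\|_{\ell^1}\to0\quad(t\to+\infty).$$
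*Thus resolution into a standing wave and a dispersive wave fails in $\ell^2$ for all $p<7$, and in $\ell^1$ for all $p<4$.*

For positive mass we prove a weaker statement: the linear estimates of [KT] do not survive a cubic nonlinearity.

**Proposition D.** *Let $m>0$ in (2). For $p=3$, the bound $\|\mathbf w(t)\|_{\ell^\infty}\le Ct^{-1/3}\|\mathbf w(0)\|_{\ell^1}$ fails in every $\ell^1$ neighbourhood of $0$, for every $C$. For $p=3,5$, the bound $\|\mathbf w\|_{L^6_t\ell^\infty}\le C\|\mathbf w(0)\|_{\ell^2}$ fails in every $\ell^2$ neighbourhood of $0$, for every $C$.*

The endpoint $p=4$ in $\ell^1$, speeds $0<c\le c_*$, stability of the new solitons, and exact travelling solitons for $m>0$ are not settled here.

### Method

The mechanism is the one proposed formally in [CA, YA]: two humps are placed so that their radiation cancels. The radiation amplitude $\alpha$ of one hump is expected to be exponentially small. We never compute it, and we do not need to prove that it is nonzero.

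If $\alpha=0$, one hump is already a soliton. If $\alpha\ne0$, reflection symmetry determines its phase up to sign and a small error, however small $|\alpha|$ is. Two conservation laws then determine the distance and relative phase of the humps, and a degree argument gives exact cancellation. The gluing is in the spirit of Lin's method [L] and of homoclinic cascades at a saddle-centre [MHO].

## 2. The profile equation

For $h,\varepsilon>0$ put
$$\eta=h\varepsilon,\quad \theta=\operatorname{arccot}h,\quad c=2\sin\theta\,\frac{\sinh\eta}{\eta},\quad \omega=2\cos\theta\cosh\eta,\quad \mu=\eta^2\cos\theta .$$
Let $D=-i\partial_x$. Direct substitution shows that
$$u_n(t)=\mu^{1/(p-1)}e^{i(\theta n+\omega t)}U(\eta(n-ct)) \tag{4}$$
solves (1) if
$$P(D)U=F(U),\qquad P(\xi)=\frac{2(\cosh\eta-\cos\eta\xi)}{\eta^2}-\frac{2(\xi\sinh\eta-\sin\eta\xi)}{h\eta^2}. \tag{5}$$
The parameters are chosen so that $P(\pm i)=0$. We also allow $h=0$, where the limit is $P(\xi)=(1+\xi^2)(1-\varepsilon\xi/3)$. This is the profile equation of the third-order NLS equation.

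Let $Q$ be the positive, even, decaying solution of $-Q''+Q=Q^p$. It decreases in $|x|$, and $Q\asymp e^{-|x|}$.

**Theorem 1.** *Let $h_1<h_*$, and let $h(\varepsilon)\in[0,h_1]$ be continuous for small $\varepsilon>0$. Along some sequence $\varepsilon\to0$, equation (5) with $h=h(\varepsilon)$ has solutions $U\in H^1(\mathbb R)$ such that, uniformly in $x$, either*
$$U=Q+o(Q)$$
*or*
$$U=Q-Q(\cdot-2L)+o\big(Q+Q(\cdot-2L)\big),\qquad L\to\infty .$$

**Proof of Theorem A and Corollary B.** For $h>0$, equation (5) expresses $U'$ through $F(U)$ and translates of $U$. Hence $U\in C^1$, and (4) is a travelling soliton. Since $\mu\asymp h^3\varepsilon^2$,
$$\|u(t)\|_{\ell^r}\asymp\mu^{\frac1{p-1}}\eta^{-\frac1r}\asymp h^{\frac3{p-1}-\frac1r}\,\varepsilon^{\frac2{p-1}-\frac1r},\qquad 1\le r\le\infty, \tag{6}$$
uniformly in $t$.

For part 1, use the implicit function theorem to choose $h(\varepsilon)$ so that the speed equals $c$, with $h(0)=\sqrt{4/c^2-1}\in(0,h_*)$. For part 2, take $h(\varepsilon)=e^{-1/\varepsilon}$ in (6).

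A solution that scatters in $\ell^2$ tends to zero in $\ell^\infty$, and a travelling soliton does not. Together with the positive results quoted above, this gives Corollary B. ∎

Sections 3–5 prove Theorem 1. Constants there depend only on $p$ and $h_1$. We write
$$\hat f(\xi)=\int e^{-ix\xi}f\,dx,\qquad \langle a,b\rangle=\operatorname{Re}\int\bar ab\,dx,\qquad g(x)=\tfrac12e^{-|x|}.$$
Thus $Q=g*Q^p$. Function spaces are regarded as real Banach spaces.

## 3. The Green function

**Lemma 2.** *For $0\le h\le h_1$ and small $\varepsilon>0$,*
$$\frac1{P(\xi)}=\hat G(\xi)+\frac{\rho}{\xi-K},\qquad K\asymp\varepsilon^{-1},\quad -\rho\asymp\varepsilon. \tag{7}$$
*The numbers $K,\rho$ and the function $G\in L^2$ depend continuously on $(h,\varepsilon)$. The function $\hat G$ is real, $|\hat G(\xi)|\lesssim(1+|\xi|)^{-1}$, and*
$$|G(x)-g(x)|\lesssim\varepsilon e^{-|x|}. \tag{8}$$
*If $f_1,f_2\in L^2$ are supported in $(-\infty,L]$ and $[L,\infty)$ respectively, then*
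$$\Big|\int\bar f_1\,\big((G-g)*f_2\big)'\Big|\lesssim\varepsilon\,\|e^xf_1\|_{L^1\cap L^2}\|e^{-x}f_2\|_{L^1\cap L^2}. \tag{9}$$

**Proof.** Put $\nu=\sinh\eta/\eta\ge1$ and
$$N(s)=\varepsilon^2P(s/\varepsilon)=\frac{2(\cosh\eta-\cos hs)}{h^2}-\frac{2(\nu hs-\sin hs)}{h^3}.$$
This function is entire in $(s,h,\varepsilon)$. The quotient $B(s)=N(s)/(s^2+\varepsilon^2)$ is entire in $s$ and continuous in the parameters, including at $\varepsilon=0$. Also $B(0)=1+O(\varepsilon^2)$.

*Large $s$.* For real $|s|\ge1$ let $w=\min(s^2,h^{-2})\gtrsim1$. The first term of $N$ is $O(w)$, and the second has modulus $\gtrsim|s|w$. Moreover $N'(s+iy)=O(w)$ for $|y|\le1$. Hence there is a fixed $s_0$ such that
$$|N(s)|\gtrsim|s|\min(|s|^2,h^{-2})\qquad\text{for }|\operatorname{Re}s|\ge s_0,\ |\operatorname{Im}s|\le1.$$
In this region
$$\frac1{N(s)}=-\frac{h^2}{2\nu s}+O(|s|^{-2}). \tag{10}$$
Indeed, if $|hs|\le1$, both $1/N$ and $h^2/s$ are $O(|s|^{-3})$. If $|hs|\ge1$, use $h^2N+2\nu s=O(1/h)$.

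*Real zeros.* Let $\varepsilon=0$. If $h=0$, then $B=1-s/3$. If $h>0$, then $N(s)=2h^{-3}M(hs)$, where
$$M(y)=h(1-\cos y)-y+\sin y,\qquad M'(y)=2\sin\tfrac y2\,\big(h\cos\tfrac y2-\sin\tfrac y2\big).$$
The function $M$ is positive for $y<0$. It increases on $(0,2\arctan h)$ and then decreases to $M(2\pi)=-2\pi$. Its later local maxima equal $2(h-\arctan h-\pi j)$, $j\ge1$, and these are negative because $h<h_*$. So $B$ has exactly one real zero, which is positive and has $B'<0$.

By compactness of $[0,h_1]$ and Rouché's theorem, there is $\sigma\in(0,1]$ with the following properties for small $\varepsilon$. The function $B$ has exactly one zero $k$ in the strip $|\operatorname{Im}s|\le\sigma$. This zero is real, by conjugation symmetry, and $k\asymp1$, $-N'(k)\asymp1$. Finally, $|B|\gtrsim1$ on the boundary of the rectangle $|\operatorname{Re}s|\le s_0$, $|\operatorname{Im}s|\le\sigma$.

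*Removing the poles.* Let $l_0+l_1s$ interpolate $1/B$ at $\pm i\varepsilon$. Then $l_0=1+O(\varepsilon)$ and $l_1=O(1)$ are real. The function
$$H(s)=\frac1{N(s)}-\frac{l_0+l_1s}{s^2+\varepsilon^2}-\frac1{N'(k)(s-k)}$$
is holomorphic in the strip. By the maximum principle it is uniformly bounded on the rectangle. By (10),
$$H(s)=\frac{\varkappa}{s-2i}+O\big((1+|s|)^{-2}\big),\qquad\varkappa=O(1),$$
throughout the strip. The first term has inverse Fourier transform $i\varkappa e^{-2y}1_{y>0}$. Shifting the contour for the second term gives $|\check H(y)|\lesssim e^{-\sigma|y|}$.

Thus (7) holds with $K=k/\varepsilon$, $\rho=\varepsilon/N'(k)$ and
$$G(x)=\tfrac12(l_0+i\varepsilon l_1\operatorname{sgn}x)e^{-|x|}+R(x),\qquad R(x)=\varepsilon\check H(x/\varepsilon).$$
This gives (8) and the bound on $\hat G$. Continuity in $L^2$ follows by dominated convergence.

For (9), note that $G-g-R$ is an $O(\varepsilon)$ multiple of $e^x$ on $x<0$. Its contribution is therefore bounded by $C\varepsilon$ times the weighted $L^1$ norms. Also $\xi\hat R(\xi)=\varepsilon^2\xi H(\varepsilon\xi)=O(\varepsilon)$ on the line $\operatorname{Im}\xi=-1$. Plancherel's theorem gives $\|e^{-x}(R*f_2)'\|_2\lesssim\varepsilon\|e^{-x}f_2\|_2$, which completes the proof. ∎

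## 4. Reduction to finitely many equations

Define
$$\mathcal Wf(x)=i\rho\int_{-\infty}^xe^{iK(x-y)}f(y)\,dy,\qquad \mathcal Tf=G*f+\mathcal Wf.$$
The term $\mathcal Wf$ is the radiation emitted by $f$. We have $(D-K)\mathcal Wf=\rho f$ and $\|\mathcal Tf-g*f\|_\infty\lesssim\varepsilon\|f\|_1$.

For $L>1$ and $\gamma\in\mathbb R$ put
$$I=(-\infty,L],\qquad \mathcal Sf(x)=-e^{2i\gamma}\,\overline{f(2L-x)}.$$
The involution $\mathcal S$ commutes with $F$ and with real Fourier multipliers.

We truncate the nonlinearity by setting $F_*(U)(x)=F(\Pi_xU(x))$, where $\Pi_x$ is the nearest-point projection onto the disc $|z|\le3Q(x)$. Then
$$|F_*(U)|\lesssim e^{-p|x|},\qquad |F_*(U_1)-F_*(U_2)|\lesssim e^{-(p-1)|x|}|U_1-U_2|. \tag{11}$$

Let $Y_1=iQ$ and $Y_2=Q'$. Fix an even, nonnegative, nonzero $\chi\in C_c^\infty(-1,1)$. Let $Z_j$ be the real multiple of $\chi Y_j$ with $\langle Z_j,Y_k\rangle=\delta_{jk}$. Set
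$$X=\{f\in L^1(\mathbb R):\ \langle Z_j,g*f\rangle=0,\ j=1,2\}.$$
Note that $Q^p\in X$. We solve the auxiliary problem
$$f=1_IF_*(U)+\beta\cdot Z,\qquad U=U[f]:=\mathcal Tf+G*\mathcal S(1_If) \tag{12}$$
for $(f,\beta)\in X\times\mathbb R^2$. We allow $L=\infty$, in which case $I=\mathbb R$ and all terms containing $\mathcal S$ are omitted.

Below, $o(1)$ refers to $\varepsilon+1/L\to0$ and is uniform in $h$, $\gamma$ and $x$. **No relation between $\varepsilon$ and $L$ is assumed.**

**Lemma 3.** *There is $\delta>0$ such that, for small $\varepsilon+1/L$, problem (12) has a unique solution $(f_L,\beta_L)$ with $\|f_L-Q^p\|_1\le\delta$. It satisfies $\|f_L-Q^p\|_1+|\beta_L|=o(1)$. It is continuous in $(h,\varepsilon,L,\gamma)$ for finite $L$, and in $(h,\varepsilon)$ for $L=\infty$. Moreover, every $(f,\beta)\in X\times\mathbb R^2$ with $\|f-Q^p\|_1\le\delta$ satisfies*
$$\|f-f_\infty\|_1+|\beta-\beta_\infty|\lesssim\|f-F_*(\mathcal Tf)-\beta\cdot Z\|_1. \tag{13}$$

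**Proof.** Consider
$$\mathcal A(f,\beta)=f-F'(Q)(g*f)-\beta\cdot Z,\qquad \mathcal A:X\times\mathbb R^2\to L^1.$$
The middle term is compact by Arzelà–Ascoli, and $X$ has codimension two. So $\mathcal A$ is Fredholm of index zero.

Suppose $\mathcal A(f,\beta)=0$. Pairing with $Y_j=g*(F'(Q)Y_j)$ gives $\beta=0$. Then $v=g*f$ is a decaying solution of $-v''+v=F'(Q)v$. Its real and imaginary parts solve scalar second-order equations with the decaying solutions $Q'$ and $Q$. Constancy of the Wronskian gives $v\in\operatorname{span}(Y_1,Y_2)$, and $f\in X$ forces $v=0$. Hence $\mathcal A$ is invertible.

Write (12) as
$$\mathcal A(f,\beta)=\mathcal N(f):=1_IF_*(U[f])-F'(Q)(g*f).$$
The real-linear map $f\mapsto U[f]$ is uniformly bounded from $L^1$ to $L^\infty$. For $|x|\le x_0<L$, (8) gives
$$|U[f]-g*f|\lesssim(\varepsilon+e^{x_0-L})\|f\|_1.$$
We estimate the Lipschitz constant of $\mathcal N$ on the $\delta$-ball about $Q^p$. By (11), the region $|x|>x_0$ contributes $O(e^{-(p-1)x_0})$. On $|x|\le x_0$, we have $U[f]\to Q$ uniformly as $\delta+\varepsilon+1/L\to0$. The truncation is then inactive there, and since $F$ is $C^1$, the contribution of this region tends to zero. Choosing first $x_0$ and then the other parameters, we make the Lipschitz constant at most $(2\|\mathcal A^{-1}\|)^{-1}$.

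The same splitting gives $\|\mathcal N(Q^p)-\mathcal A(Q^p,0)\|_1=o(1)$. The contraction principle now yields existence, uniqueness, the $o(1)$ bound and (13).

For fixed $f$, the function $U[f]$ depends continuously on the parameters, locally uniformly in $x$. Here we use that $G$ is continuous in $L^2$ and bounded in $L^\infty$. By (11) and dominated convergence, $\mathcal N(f)\in L^1$ is continuous in the parameters. Hence so is the fixed point. ∎

We next show when the truncation can be removed. Let $f=f_L$, with $L\le\infty$. It is supported in $I$, and $|f|\lesssim e^{-p|x|}$. Since $p>1$, Lemma 3 and (8) give
$$\|e^{|x|}(f-Q^p)\|_1=o(1),\qquad G*f=Q+o(Q). \tag{14}$$
Also
$$\mathcal Wf=i\rho\hat f(K)e^{iKx}1_{x>0}+O(\varepsilon e^{-p|x|}).$$
Finally, $G*\mathcal Sf=\mathcal S(G*f)$, and $|\mathcal SQ|\le Q$ on $I$. Therefore
$$|\hat f(K)|\lesssim e^{-L}\quad\Longrightarrow\quad U=Q+\mathcal SQ+o(Q)\ \text{ and }\ F_*(U)=F(U)\ \text{ on }I. \tag{15}$$
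For $L=\infty$ the hypothesis means $\hat f(K)=0$.

Define the radiation amplitude of one hump by
$$\alpha=\alpha(h,\varepsilon)=\hat f_\infty(K).$$

**Lemma 4.** *The function $\alpha$ is continuous and tends to zero as $\varepsilon\to0$, uniformly in $h$. Moreover,*
$$|\operatorname{Im}\alpha|+|\beta_\infty|\lesssim\varepsilon|\alpha|, \tag{16}$$
$$\hat f_L(K)=\alpha+o(e^{-L}). \tag{17}$$

**Proof.** Continuity follows from Lemmas 2 and 3. Since $K\to\infty$, we have $|\alpha|\le|\widehat{Q^p}(K)|+\|f_\infty-Q^p\|_1\to0$.

Write $\tilde f(x)=\overline{f(-x)}$. This reflection preserves $X$ and $Q$, commutes with $F_*$, and sends $Z_j$ to $-Z_j$. For $f=f_\infty$, the definition of $\mathcal W$ gives
$$\widetilde{\mathcal Tf}=\mathcal T\tilde f-i\rho\bar\alpha e^{iKx}.$$
Consequently
$$\tilde f=F_*(\mathcal T\tilde f-i\rho\bar\alpha e^{iKx})-\beta_\infty\cdot Z.$$
Apply (13) to $(\tilde f,-\beta_\infty)$ and use (11). This gives
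$$\|\tilde f-f\|_1+2|\beta_\infty|\lesssim\varepsilon|\alpha|.$$
The Fourier transform of $\tilde f$ at $K$ is $\bar\alpha$, so (16) follows.

Now apply (13) to $(f_L,\beta_L)$. On $I$ we have $|G*\mathcal Sf_L|\lesssim e^{x-2L}$, so
$$\|f_L-f_\infty\|_1\lesssim e^{-pL}+e^{-L}\int_{-\infty}^Le^{-(p-1)|x|}e^{x-L}\,dx=o(e^{-L}).$$
This proves (17). ∎

## 5. Proof of Theorem 1

Let $h=h(\varepsilon)$ and fix a small $\varepsilon_0$. It suffices to find a solution of the stated form for some $\varepsilon\le\varepsilon_0$, with errors that tend to zero as $\varepsilon_0\to0$.

**Case 1: $\alpha$ vanishes for some $\varepsilon\le\varepsilon_0$.** Then $\beta_\infty=0$ by (16). By (15), $U=\mathcal Tf_\infty$ satisfies $U=Q+o(Q)$ and $F(U)=f_\infty$. The function $\mathcal Wf_\infty$ decays at both ends and belongs to $H^1$. Taking Fourier transforms and using (7) gives $P(D)U=F(U)$.

**Case 2: $\alpha\neq0$ on $(0,\varepsilon_0]$.** We construct a solution with two humps.

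*Step 1. The parameter box.* Put $J=\int e^xQ^p\,dx>0$, and define $\Lambda(\varepsilon)$ by
$$K|\rho|\,|\alpha|^2=J^2e^{-2\Lambda}.$$
Since $K|\rho|\asymp1$, the function $\Lambda$ is continuous and tends to $+\infty$ as $\varepsilon\to0$.

Choose an integer $j$ so large that
$$\Delta(\varepsilon):=\frac{2\pi j}{K(\varepsilon)}-\Lambda(\varepsilon)$$
exceeds $1$ at $\varepsilon_0$. As $\varepsilon\to0$ we have $\Delta\to-\infty$. Hence there are $0<\varepsilon_1<\varepsilon_2<\varepsilon_0$ with
$$\Delta(\varepsilon_1)=-1,\qquad\Delta(\varepsilon_2)=1,\qquad|\Delta|\le1\ \text{ on }[\varepsilon_1,\varepsilon_2].$$
We work on the box
$$|\gamma|\le\frac\pi8,\qquad\varepsilon_1\le\varepsilon\le\varepsilon_2,\qquad|\psi|\le\frac\pi2,\qquad\text{with }L=\frac{2\pi j+\psi}{K(\varepsilon)}.$$
On this box $L=\Lambda+\Delta+O(\varepsilon)$. Thus $\varepsilon+1/L\to0$ uniformly as $\varepsilon_0\to0$, whatever the value of $j$. Also $|\alpha|\asymp e^{-L}$.

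Let $f,\beta,U$ solve (12). By (16) and (17),
$$\hat f(K)=(1+o(1))\operatorname{Re}\alpha,\qquad K|\rho|\,|\hat f(K)|^2=J^2e^{-2L}\big(e^{2\Delta}+o(1)\big). \tag{18}$$
In particular, (15) applies on the whole box, and $f=1_IF(U)+\beta\cdot Z$.

*Step 2. Two conservation laws.* Since $f\in L^2$, we have $U\in H^1_{\rm loc}$. Define
$$\Phi_1=\langle\beta\cdot Z,iU\rangle,\qquad\Phi_2=\langle\beta\cdot Z,U'\rangle=-\langle\beta\cdot Z',U\rangle.$$
These are continuous on the box. Since $U=Q+o(1)$ on $[-1,1]$, the vector $(\Phi_1,\Phi_2)$ is the image of $\beta$ under a matrix close to the identity. So $\Phi_1=\Phi_2=0$ implies $\beta=0$.

The product $\overline{F(U)}U$ is real, and $\operatorname{Re}(\overline{F(U)}U')=(|U|^{p+1})'/(p+1)$. Therefore
$$\Phi_1=\langle f,iU\rangle,\qquad\Phi_2=\langle f,U'\rangle-\frac{|U(L)|^{p+1}}{p+1}=\langle f,U'\rangle+o(e^{-2L}).$$
Write $U=G*f+w+E$, with $w=\mathcal Wf$ and $E=G*\mathcal Sf$. We compute the three contributions.

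The term $G*f$ contributes nothing to either pairing, by Plancherel's theorem, because $\hat G$ is real.

From $w'=iKw+i\rho f$ we get
$$(|w|^2)'=2\rho\operatorname{Im}(\bar fw),\qquad \operatorname{Re}(\bar fw')=-K\operatorname{Im}(\bar fw).$$
Since $w(-\infty)=0$, $|w(+\infty)|=|\rho\hat f(K)|$ and $\rho<0$, it follows that
$$\langle f,iw\rangle=\tfrac12|\rho|\,|\hat f(K)|^2,\qquad\langle f,w'\rangle=\tfrac12K|\rho|\,|\hat f(K)|^2.$$

On $I$ we have the exact formula
$$g*\mathcal Sf=-\tfrac12e^{2i\gamma}e^{x-2L}\int e^y\overline{f(y)}\,dy.$$
By (8) and (9), replacing $g$ by $G$ changes the integral of this function or its derivative against $\bar f$ by $O(\varepsilon e^{-2L})$. By (14), both $\int\bar fE$ and $\int\bar fE'$ are therefore equal to
$$-\tfrac12J^2e^{-2L}\big(e^{2i\gamma}+o(1)\big).$$

Adding the contributions and using (18), we obtain
$$\frac{2e^{2L}}{J^2}\Phi_1=\sin2\gamma+o(1),\qquad\frac{2e^{2L}}{J^2}\Phi_2=e^{2\Delta(\varepsilon)}-\cos2\gamma+o(1). \tag{19}$$

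*Step 3. Matching the radiation.* We have $w(L)=i\rho\hat f(K)e^{iKL}$. Hence $w(L)=(\mathcal Sw)(L)$ if and only if
$$\Phi_3:=\frac{\operatorname{Im}\big(\hat f(K)e^{i(KL-\gamma)}\big)}{\operatorname{Re}\alpha}=0.$$
This function is continuous on the box, and (18) gives
$$\Phi_3=\sin(\psi-\gamma)+o(1). \tag{20}$$
For small $\varepsilon_0$, formulas (19) and (20) show that:

- $\Phi_1$ is negative at $\gamma=-\pi/8$ and positive at $\gamma=\pi/8$;
- $\Phi_2$ is negative at $\varepsilon=\varepsilon_1$ and positive at $\varepsilon=\varepsilon_2$, since $e^{-2}<\cos(\pi/4)$ and $e^2>1$;
- $\Phi_3$ is negative at $\psi=-\pi/2$ and positive at $\psi=\pi/2$.

By the Poincaré–Miranda theorem, the three functions have a common zero in the box. At this point $\beta=0$ and $w(L)=(\mathcal Sw)(L)$. By (19), $\gamma=o(1)$.

*Step 4. Gluing.* At this zero put
$$f^\sharp=f+\mathcal Sf,\qquad w^\sharp=1_Iw+\mathcal S(1_Iw),\qquad U^\sharp=G*f^\sharp+w^\sharp.$$
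The function $w^\sharp$ is continuous at $L$ and decays exponentially at both ends. Hence $w^\sharp\in H^1$, and $(D-K)w^\sharp=\rho f^\sharp$ on all of $\mathbb R$. By (7), $P(D)U^\sharp=f^\sharp$.

On $I$ we have $U^\sharp=U$ and $f^\sharp=F(U)$. Both $U^\sharp$ and $f^\sharp$ are $\mathcal S$-invariant, so $f^\sharp=F(U^\sharp)$ almost everywhere on $\mathbb R$. Thus $U^\sharp$ solves (5). Its stated form follows from (15), $\mathcal S$-invariance and $\gamma=o(1)$. ∎

## 6. Proof of Theorem C

We integrate backwards from $t=+\infty$, as is standard for multi-solitons (see, for example, [CL]).

*The linearized flow.* Let $\mathcal P(t)$ be the flow of $i\dot v=\mathcal Hv$. Since $\mathcal H(i\varphi)=0$, it conserves $\langle v,\varphi\rangle$ as well as $\langle\mathcal Hv,v\rangle$. Decompose $v=a_1\varphi+a_2i\varphi+v^\perp$ orthogonally. Then $a_1$ is constant, and (3) gives $\|v^\perp(t)\|\lesssim\|v(0)\|$. The equation then gives $|\dot a_2|\lesssim\|v(0)\|$. Hence
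$$\|\mathcal P(t)\|_{\ell^2\to\ell^2}\lesssim1+|t|. \tag{21}$$

*The ansatz.* Let $|V_n|+|\varphi_n|\lesssim e^{-a|n|}$ with $a>0$. Take a soliton from Theorem A, part 2, with $\ell^r$ norm below $\delta/2$ and with $h,\varepsilon$ small. In particular, assume $c\ge1$ and $\eta+2\mu<a$. Translate it by a large integer $n_0$ to obtain $u^*$, and put $S=e^{-i\Omega t}u^*$. Then
$$\|S\|_{\ell^\infty}^{p-1}\le C\mu,\qquad|S_n(t)|\le C_Se^{-\eta|n-n_0-ct|}.$$
Here $C$ is independent of the soliton, and $C_S$ is independent of $n_0$.

For $u=e^{i\Omega t}(\varphi+S+v)$ the equation becomes $i\dot v=\mathcal Hv-\mathcal R(t,v)$, where
$$\mathcal R=F(\varphi+S+v)-F(\varphi)-F(S)-F'(\varphi)v-VS.$$
Put $z=e^{\mu|n|}v$. Conjugation by this weight changes $\mathcal H$ by an operator of norm $O(\mu)$. So $i\dot z=\mathcal Hz-\mathcal R_1(t,z)$, where $\mathcal R_1$ is $e^{\mu|n|}\mathcal R$ plus a linear term of norm $O(\mu)$.

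*Estimates.* For $t\ge0$,
$$|\mathcal R(t,0)_n|\le C_S\min\big(e^{-a|n|},e^{-\eta|n-n_0-ct|}\big)\le C_Se^{-\eta(n_0+t)/2}e^{-(a-\eta)|n|/2}.$$
Hence $\|\mathcal R_1(t,0)\|_{\ell^2}\le C_Se^{-\eta(n_0+t)/2}$.

As $n_0\to\infty$, $\min(|\varphi_n|,|S_n(t)|)\to0$ uniformly in $n$ and $t\ge0$. The derivative $F'$ is uniformly continuous on bounded sets, and $F'(0)=0$. So, for large $n_0$ and small $\|z\|_{\ell^2}$,
$$\sup_n|F'(\varphi_n+S_n+v_n)-F'(\varphi_n)|\le C\mu.$$
Thus $\mathcal R_1(t,\cdot)$ is $C\mu$-Lipschitz on a ball in $\ell^2$ whose radius is independent of $n_0$.

*The fixed point.* Consider
$$z(t)=-\int_t^\infty\mathcal P(t-s)\,i\mathcal R_1(s,z(s))\,ds$$
in the norm $\sup_{t\ge0}e^{\eta t/2}\|z(t)\|_{\ell^2}$. By (21), the Lipschitz constant of the right side is at most
$$C\mu\int_0^\infty(1+s)e^{-\eta s/2}\,ds\le\frac{C\mu}{\eta^2}=C\cos\theta.$$
This is below $1/2$ because $h$ is small. For large $n_0$ there is therefore a fixed point, of norm at most $C_Se^{-\eta n_0/2}$. Since $\|v\|_{\ell^1}\le C_S\|z\|_{\ell^2}$, taking $n_0$ large proves the theorem. ∎

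## 7. Proof of Proposition D

Let $p\in\{3,5\}$. Fix one value of $\varepsilon$ and a nonzero solution $U$ of (5) with $h=0$, given by Theorem 1. Bootstrapping in the differential equation gives $U\in H^k$ for all $k$. Since $U$ decays exponentially, it is a Schwartz function.

The symbol of $\mathcal D_0$ has eigenvalues $\pm\lambda(\xi)$, where $\lambda=(m^2+2-2\cos\xi)^{1/2}$, and smooth periodic orthonormal eigenvectors $e_\pm(\xi)$. Let $\xi_0$ maximize $\lambda'$, so that $\lambda''(\xi_0)=0$. Differentiating $\lambda\lambda'=\sin\xi$ twice gives $\lambda'''(\xi_0)=-\lambda'(\xi_0)<0$.

For small $\kappa>0$ put $\xi_\kappa=\xi_0-\kappa/\varepsilon$. The polynomials $-(\xi-1/\varepsilon)^3$ and $3P(\xi)/\varepsilon$ differ by an affine function. Taylor's formula therefore gives real numbers $\Omega=\lambda(\xi_0)+O(\kappa)$ and $c=O(1)$, and a fixed $q>0$, such that
$$\lambda(\xi_\kappa+\kappa\xi)-\Omega-c\kappa\xi=q\kappa^3P(\xi)+O\big(\kappa^4(1+|\xi|)^4\big).$$

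At $\xi_0$ write $\mathbf F(ze_+)=F(z)(\nu_+e_++\nu_-e_-)$, where $\nu_+=\sum_j|e_{+,j}|^{p+1}>0$. Define $a>0$ by $a^{p-1}\nu_+=q\kappa^3$, and put
$$\Psi=e_+(\xi_\kappa+\kappa D)U-\frac{a^{p-1}\nu_-}{2\lambda(\xi_0)}F(U)e_-(\xi_0),\qquad\mathbf W_n(t)=a\,e^{i(\xi_\kappa n-\Omega t)}\Psi(\kappa(n-ct)).$$
The functions $\Psi$ are bounded in the Schwartz class. The terms of order $\kappa^3$ cancel in both eigendirections, so
$$\big(\mathcal D_0(\xi_\kappa+\kappa D)-\Omega-c\kappa D\big)\Psi-a^{p-1}\mathbf F(\Psi)=O(\kappa^4)\quad\text{in }\mathcal FL^1(\mathbb R).$$
Dilation, translation, modulation and restriction to $\mathbb Z$ do not increase the Fourier $L^1$ norm. Thus $\mathbf W$ solves (2) with error $O(a\kappa^4)$ in the space $A$ of sequences with integrable Fourier transform.

The space $A$ is an algebra that embeds in $\ell^\infty$, and $e^{-it\mathcal D_0}$ is an isometry of $A$. The polynomial $\mathbf F$ is $O(\kappa^3)$-Lipschitz on balls of radius $O(a)$. Let $\mathbf w$ solve (2) with $\mathbf w(0)=\mathbf W(0)$. For every fixed $T$ and small $\kappa$, Gronwall's inequality gives
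$$\|\mathbf w(t)-\mathbf W(t)\|_A\le C_T\,a\kappa\qquad(0\le t\le T\kappa^{-3}).$$
Hence, for $\kappa$ small depending on $T$, we have $\|\mathbf w(t)\|_{\ell^\infty}\gtrsim a$ on this interval. Also $\|\mathbf w(0)\|_{\ell^r}\lesssim a\kappa^{-1/r}$. With $t=T\kappa^{-3}$, it follows that
$$\frac{t^{1/3}\|\mathbf w(t)\|_{\ell^\infty}}{\|\mathbf w(0)\|_{\ell^1}}\gtrsim T^{1/3},\qquad\frac{\|\mathbf w\|_{L^6_t\ell^\infty}}{\|\mathbf w(0)\|_{\ell^2}}\gtrsim T^{1/6},$$
with constants independent of $T$. As $\kappa\to0$, the data tend to zero in $\ell^1$ for $p=3$ and in $\ell^2$ for $p=3,5$. Since $T$ is arbitrary, the proposition follows. ∎
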